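\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vm}{V_{\min}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Renormalized Volume and Replica Symmetry]{Renormalized Volume and Replica Symmetry in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{introduction}

In \cite{He} and \cite{Fa}, Headrick and Faulkner studied the R\'enyi entropies of two-dimensional holographic field theories. Their calculation leads to the following problem in hyperbolic geometry. Fix $n\geq 2$ and real numbers $a_1<b_1<\cdots<a_m<b_m$, and let $X$ be the compact Riemann surface of
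\begin{equation}\label{replica}
y^n=\prod_{i=1}^m\frac{z-a_i}{z-b_i}.
\end{equation}
Among all convex cocompact hyperbolic $3$-manifolds with conformal boundary $X$, which have the least renormalized volume?

There is a finite list of candidates. Join the $2m$ branch points in pairs by disjoint arcs in the equatorial disk of the $3$-ball, and form the $n$-fold cyclic cover branched along these arcs. It is a handlebody, and it carries a unique hyperbolic metric with conformal boundary $X$. The formulae of \cite{Fa} rest on the assumption that one of these handlebodies is the minimizer. Thus it is assumed both that no other topology does better and that the minimizer inherits the $\Z_n$ \emph{replica symmetry} of $X$. Replica symmetry is also assumed in the derivation of the Ryu-Takayanagi formula by Lewkowycz and Maldacena \cite{LM}.

There is evidence for the assumption from conformal field theory \cite{Ha}, and from comparisons with particular non-handlebodies in \cite{Yi} and, numerically in genus two, in \cite{MRW}. Fillings with incompressible boundary can be excluded: their renormalized volume is nonnegative \cite{BBB}, whereas a surface with a reflection bounds a handlebody of negative renormalized volume \cite{VP2}. This leaves the other compressible fillings and the infinitely many asymmetric handlebodies, and as far as I know the assumption has remained unproved. Even the existence of a minimizer for a given Riemann surface was posed as a question by Cremaschi, Giovannini and Schlenker \cite{CGS}.

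This paper settles both problems. We show that every closed Riemann surface of genus at least two has a minimizer, and only finitely many (Theorem~\ref{existence}). For the surfaces \eqref{replica} we show that \emph{every minimizer is one of the candidates above}, whatever $n$, $m$ and the positions of the intervals (Theorem~\ref{main}). The minimizers are also replica symmetric handlebodies for the surfaces which arise at finite temperature \cite{BDHM}.

The method comes from Graham's paper \cite{Gr}. He showed that volume renormalization does not need the Einstein equation: constant scalar curvature suffices, and it also suffices to reduce the variation of the volume to a boundary integral. We use this to enlarge the class of competitors. Theorem~\ref{comparison} says that the infimum of the renormalized volume does not drop when singular Yamabe metrics on manifolds of arbitrary topology are admitted. In the larger class one can cut a minimizer along a minimal surface and double the halves. The variation of the volume of a half is a boundary integral of the second fundamental form of the cut, so the cut must be totally geodesic. This produces enough reflections to determine the minimizer.

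Several other ideas are borrowed. The comparison rests on Perelman's theorem for closed manifolds. Applying it to a double along a minimal surface is due to Agol, Storm and Thurston \cite{AST}, and Calegari, Freedman and Walker \cite{CFW} drew from this a reflection inequality for finite volume manifolds. Cut-and-paste arguments for the gravitational action, conditional on a minimum principle, appear in \cite{CMW}. For spherical conformal infinity there are volume comparison theorems in \cite{BC}, \cite{DKM}, and the device of transplanting a large region into a closed hyperbolic manifold is used in \cite{SC}. Renormalized volume under geometric limits is studied in \cite{VP1}.

{\it Conventions.} A {\it filling} of $X$ is a connected oriented convex cocompact hyperbolic $3$-manifold together with an identification of its conformal boundary with $X$. A {\it minimizer} is a filling of least renormalized volume. We do not consider orbifolds, complex metrics, or continuation to nonintegral $n$. The surface $X$ is always connected and of genus at least two. In lower genus the only fillings are the ball and solid tori, whose volumes are explicit.

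In \S\ref{asymptotics} we define the renormalized functionals and prove a compactness property of fillings. The comparison theorem and the existence of minimizers are in \S\ref{comp}. In \S\ref{variations} we cut a minimizer and compute the variation, and in \S\ref{replicas} we apply the result to replica surfaces.

\section{Asymptotics}\label{asymptotics}

Let $h$ be the hyperbolic metric of $X$ and $|X|$ its area. Our model end is the hyperbolic metric $g_0=ds^2+\cosh^2\!s\,h$. Let $Y$ be a compact connected oriented $3$-manifold with $\pa Y=X$. We call a metric $g$ on its interior \emph{admissible} if on a collar $X\times[s_0,\infty)$ it has the form
\begin{equation}\label{admissible}
g=ds^2+\ga_s,\qquad \ga_s=\cosh^2\!s\,h+q+O(e^{-s}),\qquad \tr_hq=0 .
\end{equation}
Here $q$ is a symmetric $2$-tensor on $X$, and the error, measured by $h$, satisfies the same bound after any number of differentiations. We write $Y_S$ for the compact region bounded by $X\times\{S\}$.

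For any metric $ds^2+\ga_s$, put $B=\frac12\ga^{-1}\ga'$, where $'=\pa_s$. Its scalar curvature is
\begin{equation}\label{scalar}
R=R_{\ga_s}-2\tr B'-(\tr B)^2-\tr B^2 .
\end{equation}
In \eqref{admissible}, $B-(\tanh s)I$ is $O(e^{-2s})$ and its trace is $O(e^{-3s})$. Therefore
\begin{equation}\label{decay}
R_g+6=O(e^{-3s}),\qquad dv_g=\big(1+O(e^{-3s})\big)\,dv_{g_0}.
\end{equation}
The same calculation applies if $q$ depends on $s$ and is bounded with its derivatives. Fix a cutoff function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then for two admissible ends $g$, $g'$, the estimates \eqref{decay} hold uniformly in $S$ for
\begin{equation}\label{splice}
\chi(s-S)\,g+\big(1-\chi(s-S)\big)\,g' .
\end{equation}

Set $R_-=\max(-R,0)$, $j(g)=(R_-/6)^{3/2}dv_g$ and $a(S)=\int_0^S\cosh^2\!s\,ds$. By \eqref{decay}, the limits
\[
V(g)=\lim_{S\to\infty}\big(\Vol_g(Y_S)-|X|\,a(S)\big),\qquad
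J(g)=\lim_{S\to\infty}\Big(\int_{Y_S}j(g)-|X|\,a(S)\Big)
\]
exist. If $R_g\geq-6$, then $J(g)\leq V(g)$, with equality exactly when $R_g=-6$.

The singular Yamabe metric of a conformal class on $Y$ with umbilic boundary is smoothly conformally compact \cite{ACF}. In the normal form with geodesic defining function $r=2e^{-s}$ it is admissible, since umbilicity and \eqref{scalar} give the first terms of \eqref{admissible}. For this metric $J=V$ is the renormalized volume of \cite{Gr}, up to the constant $\frac12|X|\log2$. Working with $J$ spares us from solving the Yamabe equation again each time a metric is modified.

We will need metrics with a corner. The next lemma is a version of Miao's smoothing \cite{Mi}.

\begin{lemma}\label{corner}
Suppose $g$ is admissible except along a compact part of a two-sided surface $\Si$. Suppose that near $\Si$ it has the form $d\tau^2+\ga_\tau$, where $\ga_\tau$ is continuous and is smooth up to $\tau=0$ from each side, and that $\tr B(0+)\leq\tr B(0-)$. Then $J(g)$, computed off $\Si$, is a limit of values of $J$ on smooth admissible metrics.
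\end{lemma}

\begin{proof}
Let $2k$ be the jump of $\pa_\tau\ga$ at $\tau=0$. Then $k$ has compact support, $\tr_{\ga_0}k\leq0$, and $\ga_\tau=|\tau|k+\beta_\tau$ with $\beta$ of class $C^{1,1}$. Replace $|\tau|$ by a smooth convex function $f$ with $f=|\tau|$ for $|\tau|\geq\delta$ and $f''\leq C/\delta$. The only term of \eqref{scalar} which is not bounded independently of $\delta$ is $-f''\tr(\ga^{-1}k)$, and $\tr(\ga^{-1}k)\leq C\delta$ for $|\tau|\leq\delta$. So $R_-$ stays bounded on the altered set, whose volume is $O(\delta)$, and $J$ changes by $O(\delta)$. Finally mollify the resulting $C^{1,1}$ metric on a compact set. The mollifications converge in $C^1\cap W^{2,2}$, so their values of $J$ converge.
\end{proof}

Now let $M=\HH^3/\Ga$ be a filling of $X$. Let $f:\HH^2\to S^2$ be the developing map of $X$, which is a covering of a component of the domain of discontinuity, and let $\phi$ be its Schwarzian derivative. We recall the description of the end of $M$ by Epstein surfaces (see \cite{KS}, \cite{BBB}). Let $Q$ be the trace-free endomorphism with $h(Q\cdot,\cdot)=-\operatorname{Re}\phi$. Its eigenvalues are $\pm\|\phi\|$, where $\|\phi\|$ is the pointwise norm. There is a map $\Psi:X\times\mathbb{R}\to M$ which pulls back the hyperbolic metric to
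\begin{equation}\label{epstein}
ds^2+h\big((\cosh s+e^{-s}Q)\,\cdot\,,(\cosh s+e^{-s}Q)\,\cdot\,\big),
\end{equation}
and which for large $s$ is a diffeomorphism onto a neighborhood of infinity. So $M$ is admissible, and $V(M)$ is its usual renormalized volume, normalized as in \cite{CGS}. Set
\[
\Vm(X)=\inf\{V(M): M\text{ is a filling of }X\}.
\]

\begin{proposition}\label{compact}
We have $\Vm(X)>-\infty$. If $M_k$ are fillings of $X$ with $V(M_k)\to v<\infty$, then one of the following holds.
\begin{enumerate}
\item Infinitely many $M_k$ are the same filling.
\item There is a complete oriented hyperbolic manifold $M_\infty$ whose ends are an end \eqref{epstein} over $X$ and a finite nonzero number of rank two cusps, and $V(M_\infty)\leq v$.
\end{enumerate}
\end{proposition}

In (2), $V$ is defined as before, with the volume of the cusps included.

\begin{proof}
Let $\ell$ be the systole of $X$. For every filling, $f$ is injective on disks of radius $\ell/2$, so the Kraus-Nehari inequality gives $\|\phi\|\leq K=\frac32\coth^2(\ell/4)$. Fix $s_0$ with $e^{2s_0}>1+2K$. On $E=X\times[s_0,\infty)$, \eqref{epstein} is a metric and the level sets of $s$ have principal curvatures at least some $\kappa>0$.

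We claim that $\Psi$ is injective on $E$. Suppose $\Psi(p_1)=\Psi(p_2)$. Choose a geodesic ray in $M$ from this point whose initial vector has nonnegative inner product with both images of $\pa_s$, and lift it from $p_1$ and from $p_2$. Along each lift $\dot s(0)\geq0$ and $\ddot s\geq\kappa(1-\dot s^2)$. So both lifts exist for all time and have $s\to\infty$. They eventually coincide, and hence $p_1=p_2$.

Put $s_1=s_0+1$. The area element of \eqref{epstein} is $(\cosh^2\!s-e^{-2s}\|\phi\|^2)\,dv_h$, so
\begin{equation}\label{core}
V(M)=\Vol(M_{s_1})-|X|\,a(s_1)-\tfrac12e^{-2s_1}\int_X\|\phi\|^2\,dv_h .
\end{equation}
This bounds $V$ from below.

Pass to a subsequence along which the $\phi_k$ converge and the $M_k$, based at a point of $X\times\{s_1\}$, converge geometrically to some $M_\infty$. The ends converge to an embedded end of $M_\infty$ of the form \eqref{epstein}. The complement of $\{s>s_1\}$ in $M_\infty$ has volume at most $\lim\Vol((M_k)_{s_1})$, so $V(M_\infty)\leq v$ by \eqref{core}. This complement has finite volume and compact boundary, so it is the union of a compact set and finitely many rank two cusps. If there are no cusps, then for large $k$ there is a diffeomorphism $M_\infty\to M_k$ inducing the identity on $X$. By Marden's isomorphism theorem \cite{Ma}, $M_k$ and $M_\infty$ are then the same filling.
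\end{proof}

\section{Comparison}\label{comp}

\begin{theorem}\label{comparison}
For every $Y$ with $\pa Y=X$ and every admissible metric $g$ on its interior,
\[
J(g)\geq\Vm(X).
\]
In particular, $V(g)\geq\Vm(X)$ if $R_g\geq-6$, and then equality holds only if $g$ is hyperbolic.
\end{theorem}

The proof transplants a large part of $Y$ into a closed hyperbolic manifold. We use three known results. In them $\|N\|$ is the simplicial volume, scaled so that it equals the volume when $N$ is hyperbolic.

\smallskip
(a) If $N$ is a closed oriented $3$-manifold and $R_g\geq-6$, then $\Vol_g(N)\geq\|N\|$. This is due to Perelman \cite{Pe}; see \cite{AST}.

(b) Simplicial volume is additive under connected sum and under gluing along incompressible tori, and it does not increase under Dehn filling (\cite{Gv}, \cite{So}, \cite[\S6.5]{Th}).

(c) Given a compact domain in a convex cocompact hyperbolic $3$-manifold and $\delta>0$, there is an embedding of the domain into a closed oriented hyperbolic $3$-manifold for which the two metrics differ by less than $\delta$ in $C^2$. This is Brooks' construction \cite{Br}. After a small deformation, the conformal boundary is packed by small circles with triangular interstices. One removes the half-spaces over the circles and the dual circles, doubles along each of the two families of faces, and performs long Dehn fillings.

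\smallskip
From (a) it follows that for any metric $g$ on $N$,
\begin{equation}\label{perelman}
\int_Nj(g)\geq\|N\| .
\end{equation}
Indeed, we may assume $\|N\|>0$. By (a) and scaling, $N$ has no metric with $R\geq0$. So some conformal metric $u^4g$ has scalar curvature $-6$, that is, $-8\Delta u+Ru=-6u^5$. Multiplying by $u$ and integrating gives $6\int u^6\leq\int R_-u^2$. H\"older's inequality then yields $\Vol_{u^4g}(N)\leq\int j(g)$, and (a) applies to $u^4g$.

\begin{proof}[Proof of Theorem~\ref{comparison}]
We first associate a filling $M$ to $Y$. Let $Y'$ be the prime summand of $Y$ containing $X$. Cut $Y'$ along a maximal family of disjoint, pairwise nonparallel incompressible tori, and let $Y''$ be the piece containing $X$. It is irreducible and atoroidal, and it is not Seifert fibered because $X$ has genus at least two. By Thurston's hyperbolization theorem (see \cite{Ka}), it has a geometrically finite structure whose cusps are exactly its boundary tori. By the Dehn filling theorem for such manifolds (\cite{BO}, \cite{Co}), these tori can be filled to give a convex cocompact manifold $M$ in which each component of the link $L$ of core curves is homotopically nontrivial. The link may be empty. After a quasiconformal deformation, the conformal boundary of $M$ is $X$. Let $g'$ be its hyperbolic metric. We will show that $J(g)\geq V(M)$.

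Take $S$ so large that $M_S$ contains $L$ and the convex core of $M$. Let $g_S$ be the metric on $Y$ which equals $g$ on $Y_S$ and is given by \eqref{splice} on the end. By \eqref{decay},
\begin{equation}\label{difference}
\int_{Y_{S+2}}j(g_S)-\Vol(M_{S+2})=J(g)-V(M)+O(e^{-S}).
\end{equation}
Embed $M_{S+2}$ in a closed hyperbolic manifold $N_0$ as in (c). Let $N$ be obtained from $N_0$ by replacing $M_{S+2}$ with $Y_{S+2}$, using the identity map of $X$.

For small $\delta$, each component of $L$ is homotopic in $N_0$ to a curve of small geodesic curvature, so is nontrivial in $N_0$. Hence the exterior $N_1$ of $L$ in $N_0$ is irreducible. It is not a solid torus, so its boundary is incompressible. Now $N$ is obtained from $N_1$ and the other pieces of $Y'$ by gluing along incompressible tori and then taking a connected sum. So (b) gives
\[
\|N\|\geq\|N_1\|\geq\|N_0\|=\Vol(N_0).
\]

Give $N$ the metric which equals $g_S$ on $Y_{S+1}$ and equals the metric of $N_0$ outside $Y_{S+2}$, interpolating by a cutoff on $X\times[S+1,S+2]$. On this band the two metrics are $\delta$-close in $C^2$. Apply \eqref{perelman}, cancel $\Vol(N_0\setminus M_{S+2})$ from both sides, and let $\delta\to0$ with $S$ fixed. This shows that the left side of \eqref{difference} is nonnegative. Letting $S\to\infty$ gives $J(g)\geq V(M)\geq\Vm(X)$.

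If $R_g\geq-6$ and $V(g)=\Vm(X)$, then $R_g=-6$ and $g$ minimizes $J$. The derivative of $J$ in a compactly supported direction $k$ is then $\frac14\int\langle\Ric+2g,k\rangle\,dv_g$. So $\Ric=-2g$.
\end{proof}

We can now answer the question of \cite{CGS}.

\begin{theorem}\label{existence}
The set of minimizers of $X$ is nonempty and finite.
\end{theorem}

\begin{proof}
It suffices to exclude case (2) of Proposition~\ref{compact} when $v=\Vm(X)$. Cut off each cusp of $M_\infty$ along a horospherical torus. If the torus has area $A$, the part removed has volume $A/2$ and its boundary has $\tr B=2$. Choose a simple closed geodesic on the torus and write its length as $2\pi\sinh\rho$. There is a hyperbolic tube of radius $\rho$ whose boundary is isometric to the torus, with this geodesic as meridian. Its volume is $\frac A2\tanh\rho<\frac A2$, and its boundary has $\tr B=2\coth2\rho>2$. Gluing in these tubes gives a metric as in Lemma~\ref{corner} with $J<V(M_\infty)\leq\Vm(X)$. This contradicts Theorem~\ref{comparison}.
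\end{proof}

\section{Variations}\label{variations}

Let $c$ be a union of disjoint simple closed geodesics which is the common boundary of two connected subsurfaces $X_+$, $X_-$ with $X=X_+\cup X_-$. Denote by $2X_\pm$ their doubles, which are closed hyperbolic surfaces. We call $c$ a \emph{mirror} if it is the fixed set of an isometric involution exchanging $X_+$ and $X_-$. In that case $2X_\pm=X$.

\begin{theorem}\label{cutting}
We have
\begin{equation}\label{positivity}
2\Vm(X)\geq\Vm(2X_+)+\Vm(2X_-).
\end{equation}
Suppose that $c$ is a mirror, that $M$ is a minimizer of $X$, and that $F\subset M$ is a closed embedded minimal surface, possibly empty. Then $c$ is the boundary at infinity of a properly embedded totally geodesic surface in $M$ which is disjoint from $F$.
\end{theorem}

\begin{remark}
Inequality \eqref{positivity} is the Cauchy-Schwarz inequality expected of $e^{-\Vm}$ if it is the classical limit of a reflection positive partition function. The surface $F$ is included for use in \S\ref{replicas}, where it controls the topology of $M$.
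\end{remark}

The proof has three steps. We span $c$ by a minimal surface, bound the renormalized volume of each side from below by doubling, and vary the metric on one side. For the first two, let $(M,g)$ be any filling of $X$ and $F$ a closed embedded minimal surface in it. Let $D$ be the metric completion of $M\setminus F$, a manifold with compact minimal boundary. Let $Z=c\times[s_0,\infty)$, which is totally geodesic for $g_0$. All estimates below are taken with respect to $g_0$. Thus $g-g_0=O(e^{-2s})$ with all derivatives.

\begin{lemma}\label{span}
There is a properly embedded minimal surface $\Si\subset M$, disjoint from $F$, which divides $D$ into two parts $D_\pm$ with boundaries at infinity $X_\pm$. Outside a compact set, $\Si$ is the $g_0$-normal graph over $Z$ of a function $w$ which is $O(e^{-3s/2})$ with all derivatives.
\end{lemma}

\begin{proof}
The construction follows Anderson \cite{An}; see \cite{Si} for the compactness and regularity theory. For large $T$, minimize area among boundaries of subsets of $D$ which agree with $X_+\times(T,\infty)$ in $\{s>T\}$. Here area is measured in $\{s\leq T\}$, and any area on $\pa D$ is counted. Since $\{s=T\}$ is strictly convex, the solution meets it only in $c\times\{T\}$. As $T\to\infty$, a subsequence of the sets converges to a set $D_+$ whose boundary is locally area minimizing subject to the obstacle $\pa D$.

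This boundary is $C^{1,1}$ (\cite[Theorem 1.3]{HI}). Its mean curvature vanishes almost everywhere because $\pa D$ is minimal, so it is a smooth minimal surface. By the maximum principle, each of its components is either a component of $\pa D$ or disjoint from $\pa D$. Let $\Si$ be the union of those of the second kind, and let $D_-$ be the closure of $D\setminus D_+$.

Consider a small closed disk in $X\setminus c$ which is round for the projective structure. The half-space over it is foliated by totally geodesic planes and misses $c\times\{T\}$ for large $T$. By the maximum principle, its interior lies in $D_+$ or in $D_-$ according to the side of $c$ containing the disk. As $c$ is smooth, it is touched from both sides at every point by round disks of a fixed size. It follows that near infinity $\Si$ lies within distance $O(e^{-s})$ of $Z$.

Seen from any sequence of points going to infinity on $Z$, the set $D_+$ therefore converges to a half-space of $\HH^3$. Since $\Si$ is an area minimizing boundary, the convergence is smooth. So $\Si$ is eventually the graph of a function $w=O(e^{-s})$, and elliptic estimates give the same bound for its derivatives. The minimal surface equation now reads
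\[
(\Delta_Z-2)w=O(e^{-2s}).
\]
We have $(\Delta_Z-2)e^{-3s/2}=(\frac14-\frac32\tanh s)e^{-3s/2}\leq-e^{-3s/2}$ for large $s$. Since $w\to0$, the maximum principle gives $w=O(e^{-3s/2})$. The derivatives follow from elliptic estimates again.
\end{proof}

The parts $D_\pm$ need not be connected. Their boundaries consist of $\Si$ and components of $\pa D$, so are minimal. For a metric $\hat g$ on $D_\pm$ equal to $g$ outside a compact set, define
\[
J_\pm(\hat g)=\lim_{S\to\infty}\Big(\int_{D_\pm\cap M_S}j(\hat g)-|X_\pm|\,a(S)\Big).
\]
The level curves of $Z$ have length $O(e^s)$, so the region between $\Si$ and $Z$ has finite volume and the limit exists. Clearly
\begin{equation}\label{halves}
J_+(g)+J_-(g)=V(M).
\end{equation}

\begin{lemma}\label{double}
If $\pa D_\pm$ is minimal for $\hat g$, then $2J_\pm(\hat g)\geq\Vm(2X_\pm)$.
\end{lemma}

\begin{proof}
Consider $D_+$. Let $U$ be the unit neighborhood of $Z$. By Lemma~\ref{span}, near infinity there is a diffeomorphism, supported in $U$ and within $O(e^{-3s/2})$ of the identity with all derivatives, which carries $Z$ to $\Si$. Use it to identify the end of $D_+$ with that of $X_+\times[s_0,\infty)$, and form
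\[
g_S=\chi(s-S)\,\hat g+\big(1-\chi(s-S)\big)\,g_0 .
\]
Outside $U$, the estimates \eqref{decay} hold for $g_S$. Inside $U$ they hold with $O(e^{-3s/2})$ in place of $O(e^{-3s})$, while the level sets of $s$ in $U$ have area $O(e^s)$. So the renormalized integral of $j(g_S)$ is $J_+(\hat g)+O(e^{-S/2})$.

The mean curvature $H$ of the boundary for $g_S$ is supported in $S\leq s\leq S+1$, where it is $O(e^{-3S/2})$ with all derivatives. Choose $\omega$ with $2\pa_\nu\omega=-H$ on the boundary, $\nu$ being the outward normal. We can take $\omega$ supported within unit distance of the support of $H$, with $\|\omega\|_{C^2}=O(e^{-3S/2})$. Then $e^{2\omega}g_S$ has minimal boundary, and the integral has changed by a further $O(e^{-S/2})$.

Double $(D_+,e^{2\omega}g_S)$ along its whole boundary. Near infinity the result is exactly the model end over $2X_+$. Along the seam, $\tr B(0\pm)=0$. Compact components of the double contribute nonnegatively to the integral of $j$. Applying Lemma~\ref{corner} and Theorem~\ref{comparison} to the noncompact component gives $2J_+(\hat g)+O(e^{-S/2})\geq\Vm(2X_+)$. Let $S\to\infty$.
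\end{proof}

\begin{proof}[Proof of Theorem~\ref{cutting}]
Inequality \eqref{positivity} follows from \eqref{halves} and Lemma~\ref{double}. If $c$ is a mirror and $M$ is a minimizer, the same two facts force $2J_+(g)=\Vm(X)$. So $g$ minimizes $J_+$ among the metrics allowed in Lemma~\ref{double}.

Near a point of $\Si$, write $g=d\tau^2+\ga_\tau$ on $D_+$, where $\tau\geq0$ is the distance from $\Si$. Let $\mathring B$ be the trace-free part of $B$. Let $\psi\geq0$ be a cutoff function supported near the point, and set
\[
\eta=\psi\mathring B,\qquad g_t=d\tau^2+\ga_\tau(e^{t\eta}\,\cdot\,,\cdot).
\]
As $\tr\eta=0$, neither the volume form nor $\tr B$ depends on $t$. In particular the boundary stays minimal. By the Gauss-Bonnet theorem, the integral of the first term of \eqref{scalar} does not vary either. With a dot denoting $\pa_t|_{t=0}$, we have $\dot B=\frac12\eta'+[B,\eta]$, so $(\tr B^2)\,\dot{}=\tr(B\eta')$. The derivative of $(R_-/6)^{3/2}$ at $R=-6$ is $-\frac14$. Integration by parts in $\tau$ therefore gives
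\[
\dot J_+=\frac14\int_{D_+}\tr(B\eta')\,dv_g
=-\frac14\int_\Si\tr(B\eta)\,dv_\Si
-\frac14\int_{D_+}\tr\big((B'+(\tr B)B)\,\eta\big)\,dv_g .
\]
The tangential part of the Ricci endomorphism of $g$ is $\frac12R_{\ga_\tau}I-B'-(\tr B)B$, and it equals $-2I$. So $B'+(\tr B)B$ is a multiple of the identity and the last integral vanishes. Only the boundary term remains:
\[
\dot J_+=-\frac14\int_\Si\psi\,|\mathring B|^2\,dv_\Si .
\]
This must vanish for every $\psi$. As $\Si$ is minimal, it is totally geodesic.
\end{proof}

\section{Replicas}\label{replicas}

Let $P$ be a compact bordered Riemann surface which is a disk or an annulus. Divide $\pa P$ into two nonempty parts $A_0$ and $A_1$, each a finite union of closed arcs and circles, which meet only at the endpoints of the arcs. For $n\geq2$, take copies $P_i$ of $P$ indexed by $i\in\Z/2n$, with alternating orientations. Glue $P_i$ to $P_{i+1}$ along $A_0$ for $i$ even and along $A_1$ for $i$ odd. We call the resulting closed Riemann surface $X$ a \emph{replica surface}. If $P$ is the upper half-plane with its boundary and $A_1=\bigcup[a_i,b_i]$, then $X$ is \eqref{replica}. The finite temperature surfaces of \cite{BDHM} arise when $P$ is an annulus.

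The dihedral group $G$ of order $2n$ acts on $X$ with quotient $P$. It is generated by the reflections $i\mapsto k-i$, $k$ odd, and its orientation preserving subgroup is the replica group $\Z_n$. The fixed set of each reflection separates $n$ consecutive copies of $P$ from the other $n$, so it is a mirror. The stabilizer of every point of $X$ is generated by reflections.

\begin{theorem}\label{main}
Let $X$ be a replica surface of genus at least two. Every minimizer of $X$ is a handlebody to which the action of $G$ extends isometrically. If $X$ is \eqref{replica}, every minimizer is the $n$-fold cyclic cover of the ball branched along $m$ disjoint arcs of the equatorial disk which join the points $a_i$, $b_i$ in pairs.
\end{theorem}

\begin{remark}
Minimizers exist by Theorem~\ref{existence}. So for \eqref{replica}, $\Vm(X)$ is the least of the renormalized volumes of the $\frac1{m+1}\binom{2m}{m}$ candidates of \S\ref{introduction}. By Theorem~\ref{comparison}, no admissible metric with $R\geq-6$ on any manifold bounded by $X$ does better.
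\end{remark}

\begin{proof}
Let $M=\HH^3/\Ga$ be a minimizer, $f:\HH^2\to S^2$ the developing map of $X$, and $\Ga_0\subset\Ga$ the image of $\pi_1(X)$ under its holonomy.

If $M$ is a handlebody, put $F=\emptyset$. Otherwise, compress $X$ in $M$ as far as possible. This produces a closed embedded incompressible surface of positive genus, a component of the inner boundary of the characteristic compression body \cite{Bo}. Its fundamental group is a noncyclic subgroup $\Lambda\subset\Ga_0$. The regions $M_S$ have convex boundary for large $S$, so by \cite{FHS} this surface is homotopic to a least area map which is an embedding or a double cover of an embedded surface. Let $F$ be the image of this map. Then $\Lambda$ preserves a component $\widetilde F$ of the preimage of $F$ in $\HH^3$.

Let $\widetilde G$ be the group of all lifts to $\HH^2$ of elements of $G$, and let $\widetilde W$ be the normal subgroup generated by the reflections in $\widetilde G$. It contains all point stabilizers, so $\widetilde G/\widetilde W\cong\pi_1(P)$ by \cite{Ar}. This quotient is cyclic.

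Let $\sigma\in\widetilde G$ be a reflection. Its axis covers a component of a mirror of $X$. By Theorem~\ref{cutting}, $f$ maps the axis into the boundary circle of a plane $\Pi_\sigma\subset\HH^3$ whose projection to $M$ misses $F$. Let $\theta(\sigma)$ be the reflection in $\Pi_\sigma$. The maps $f\circ\sigma$ and $\theta(\sigma)\circ f$ are antiholomorphic and agree on the axis, so they are equal. The reflections and $\pi_1(X)$ generate $\widetilde G$. Hence the holonomy extends to a homomorphism $\theta:\widetilde G\to\operatorname{Isom}(\HH^3)$ with
\[
f\circ\alpha=\theta(\alpha)\circ f,\qquad\alpha\in\widetilde G .
\]
The group $\widehat\Ga=\theta(\widetilde G)$ contains $\Ga_0$ as a normal subgroup of finite index, so it is discrete.

The planes $\Pi_\sigma$ thus form a locally finite $\widehat\Ga$-invariant family, and the reflections in them generate the normal subgroup $W=\theta(\widetilde W)$. Such a reflection group acts simply transitively on the components of the complement of the planes, and the closure of each component is a fundamental domain (see \cite{Vi}).

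Suppose $M$ is not a handlebody. Then $\widetilde F$ is connected and misses every $\Pi_\sigma$, so it lies in one component, which $\Lambda$ must preserve. Therefore $\Lambda\cap W$ is trivial, and $\Lambda$ embeds in the cyclic group $\widehat\Ga/W$. This is a contradiction. So $M$ is a handlebody, $\Ga=\Ga_0$, and $\widehat\Ga/\Ga=G$ acts on $M$ isometrically, extending its action on $X$.

Finally let $X$ be \eqref{replica}. Then $P$ is a disk and $\widehat\Ga=W$. So $(M\cup X)/G$ is identified with a fundamental polyhedron of $W$ together with its points at infinity in the domain of discontinuity. This quotient is compact, so it is the whole closure $\Delta$ of the polyhedron in $\HH^3\cup S^2$. Thus $\Delta$ is a closed ball, $\Delta\cap S^2$ is the disk $P$, and the faces of $\Delta$ make up the complementary disk in $\pa\Delta$.

The polyhedron has no vertex in $\HH^3$. Indeed, the stabilizer of a vertex would embed in $G$, because $\Ga$ is torsion free. Its orientation preserving subgroup would be noncyclic, whereas that of $G$ is $\Z_n$. So the edges of $\Delta$ are disjoint complete geodesics. Their endpoints are the $2m$ corners of $P$, and exactly one edge ends at each corner. Now $(M\cup X)/\Z_n$ is the double of $\Delta$ along its faces. This is a ball in which the faces form the equatorial disk, and the branch locus consists of the $m$ edges.
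\end{proof}

\begin{remark}
For two intervals there are two candidates $M_1$, $M_2$, and $X$ depends on the cross-ratio
\[
x=\frac{(b_1-a_1)(b_2-a_2)}{(a_2-a_1)(b_2-b_1)}\in(0,1).
\]
The candidates are distinct fillings, so their Schwarzians differ by a nonzero $G$-invariant quadratic differential. Such differentials form a real line, dual to $\pa/\pa x$. The variational formula $dV(\mu)=\operatorname{Re}\int_X\phi\mu$ (\cite{KS}, \cite{BBB}) then shows that $V(M_1)-V(M_2)$ is strictly monotone in $x$. It vanishes at $x=\frac12$, where an automorphism of $X$ exchanges the candidates. By Theorem~\ref{main}, the minimizer among all fillings is therefore unique for $x\neq\frac12$ and changes exactly once, at $x=\frac12$. This is the transition predicted in \cite{He}.
\end{remark}

\end{document}
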